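\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Hi}{\mathrm{Hi}}
\newcommand{\Lo}{\mathrm{Lo}}
\newcommand{\poly}{\operatorname{poly}}

\title{Optimal Submodular Maximization via Comparison Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

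\begin{document}
\maketitle

\begin{abstract}
We study the maximization of a nonnegative submodular function on $n$ elements when its values are never revealed and an algorithm may only ask which of two sets is better. With values, the optimal approximation ratios are $1-1/e$ for monotone functions under a matroid constraint and $1/2$ for general functions without constraints. The algorithms attaining them add, average or divide marginal values, and comparisons do not determine the results of these operations. The guarantees previously available from comparisons were $1/2$ and $1/3-\epsilon$, respectively. We close both gaps. For every fixed $\epsilon>0$, we give randomized polynomial-time algorithms that use only comparisons and attain the ratios $1-1/e-\epsilon$ and $1/2-\epsilon$. These match the lower bounds for value oracles. The main tool is a discrete form of normal direction estimation. Comparisons yield a short list of rulers, one of which measures the function to a constant additive accuracy. A dynamic program over the level sets of a candidate normal then turns these coarse measurements into an estimate of the vector of marginal values, with an $\ell_1$ error bound that does not depend on $n$.
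\end{abstract}

\section{Introduction}

Submodular functions describe diminishing returns in summarization, recommendation and the allocation of goods. In these applications the function often stands for a person's judgment. A reader can say which of two summaries is better, and a buyer can choose between two bundles, without being able to assign a reliable number to either \cite{BVW,STK}. The information available to an algorithm is then an ordering of the subsets.

When values are available, the two basic maximization problems are well understood. For a monotone function under a matroid constraint, the continuous greedy method attains the ratio $1-1/e$ \cite{CCPV}. For a nonnegative function without constraints, the double greedy method attains $1/2$ \cite{BFNS}. Improving either ratio by a constant requires exponentially many value queries \cite{NW,FMV,Von}.

Both methods do arithmetic on the values. Continuous greedy averages the marginal value of an element over many random sets. Double greedy divides a marginal value at one set by a sum of marginal values at two sets. The ordering does not determine such quantities. For example, let $f(\emptyset)=f(\{1,2\})=0$, $f(\{1\})=\lambda$ and $f(\{2\})=1$. Every $\lambda>1$ gives a submodular function with the same ordering. Yet double greedy takes the first element with probability $\lambda/(\lambda+1)$, which can be anywhere in $(1/2,1)$.

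The classical methods that need only the ordering have weaker guarantees. The greedy method attains $1/2$ under a matroid constraint \cite{FNW}, and local search attains $1/3-\epsilon$ without constraints \cite{FMV}. To our knowledge, no better ratios were known from comparisons for either problem. This leaves the following question.

\begin{question}\label{q:main}
Can the optimal approximation ratios for submodular maximization be attained in polynomial time from comparisons alone?
\end{question}

We show that they can, up to an arbitrarily small constant. For every $\epsilon>0$, we give randomized comparison-based algorithms with running time $n^{O(\epsilon^{-4})}$ and the following guarantees.

\begin{center}
\begin{tabular}{lccc}
\hline
Problem & Earlier, comparisons & This paper & Limit with values\\
\hline
Monotone, matroid & $1/2$ & $1-1/e-\epsilon$ (Theorem~\ref{thm:matroid}) & $1-1/e$\\
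General, unconstrained & $1/3-\epsilon$ & $1/2-\epsilon$ (Theorem~\ref{thm:usm}) & $1/2$\\
\hline
\end{tabular}
\end{center}

Our starting point is the function-free approach of Scheinberg and Xiong \cite{SX} to continuous optimization. They recover the normal to a preference level set by finding directions nearly tangential to it, and they pass this normal to a first-order method. Their estimation error has a curvature term and a resolution term. The first is controlled by shrinking the comparison radius and the second by bisection. On the Boolean cube, no step is shorter than one element and there is nothing to bisect. This raises a second question.

\begin{question}\label{q:normal}
Can the normal to a level set of a submodular function, that is, its vector of marginal values, be estimated from comparisons well enough to run a first-order method?
\end{question}

Our answer has two parts. First, a constant number of reference sets forms a \emph{ruler}. Comparing a set with these references measures its value to a constant accuracy $\nu$, and a suitable ruler can be found in a list of polynomial size. A ruler is far too coarse to measure an individual marginal value, which may be of order $1/n$.

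Second, we test a whole candidate normal $c$ at once. If $c$ is correct, its level sets $\{A:\sum_{e\in A}c_e=b\}$ are nearly tangential, so all members of one level set have about the value $b$. A dynamic program finds nearly best and nearly worst members of every level set, using only comparisons. It thereby collects many small errors in $c$ into one set, where the ruler can see their sum. This gives an estimator with $\ell_1$ error at most $3I+6\nu$, where $I$ measures the departure from modularity (Theorem~\ref{thm:block}). As in \cite{SX}, there is a curvature term and a resolution term. Here neither is multiplied by a function of the dimension, which is why a constant $\nu$ suffices. A one-sided version of the test handles constraints (Theorem~\ref{thm:direction}).

Throughout, comparisons are exact, and any two subsets may be compared, feasible or not. The latter is also the convention for value oracles in \cite{CCPV}.

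\subsection{Literature review}

Balcan, Vitercik and White \cite{BVW} study the learning of combinatorial functions from pairwise comparisons. Cohen-Addad et al.\ \cite{CA} study linear combinatorial optimization with a comparison oracle. Fox and Woodruff \cite{FW} minimize symmetric submodular functions with $O(n^3)$ comparisons. In continuous optimization, Scheinberg and Xiong \cite{SX} estimate normals with a nearly optimal number of comparisons, and Richt\'arik and Mahran \cite{RM} give a nearly optimal comparison-based method for smooth convex functions.

For monotone maximization under a cardinality constraint, the greedy method already attains $1-1/e$ from comparisons \cite{NWF}. Singla, Tschiatschek and Krause \cite{STK} implement it with noisy preference queries. For partition matroids, greedy in a random order attains $0.5096$ \cite{BFFG}. The combinatorial $(1-1/e-\epsilon)$-approximations for general matroids \cite{FiW,BF} optimize weighted sums of function values, so they are not comparison-based. Approximate values do not replace exact ones either: with adversarial constant relative error, no constant ratio is attainable with polynomially many queries \cite{HS}. Our estimators therefore use exact comparisons in addition to the coarse readings.

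Several ingredients below come from earlier work. Guessing a few elements of large marginal value is the partial enumeration technique; see \cite{Svi}. The table in Section~\ref{sec:tables} is the usual knapsack dynamic program. The table in Section~\ref{sec:onesided}, and the forward induction used to analyze it, adapt the Pareto optimization method of Qian et al.\ \cite{QSYT}. Our updates of the candidate normal are online gradient steps \cite{Zin} with approximate projections, as in \cite{KKL,GK}. The outer loops are continuous greedy \cite{CCPV} and continuous double greedy \cite{BFNS}, the latter started inside the cube as in \cite{CFK}. Our contribution is the construction of rulers and the two estimators that supply these loops with directions.

\subsection{Organization and notation}

\paragraph{Notation.}
The ground set $V$ has $n\ge2$ elements. We write $S+e$ for $S\cup\{e\}$ and $S-e$ for $S\setminus\{e\}$. The indicator vector of $A$ is $\one_A$, and $\one=\one_V$. For a vector $c$, let $c(A)=\sum_{e\in A}c_e$. Inequalities and maxima of vectors are taken coordinatewise, and $t^+=\max\{t,0\}$. For $x\in[0,1]^V$, the notation $R\sim x$ means that $R$ contains each $e$ independently with probability $x_e$. Algorithms may toss coins of rational bias.

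\paragraph{Outline of the paper.}
Section~\ref{sec:model} defines the model and constructs rulers. Section~\ref{sec:normal} develops the estimators and answers Question~\ref{q:normal}. Section~\ref{sec:methods} gives the two maximization methods and answers Question~\ref{q:main}. Section~\ref{sec:summary} discusses what remains open.

\section{Submodular preferences and coarse measurements}\label{sec:model}

\subsection{Submodular functions and comparison feedback}

A function $f:2^V\to\R$ is \emph{submodular} if $f(S+e)-f(S)\ge f(T+e)-f(T)$ whenever $S\subseteq T$ and $e\notin T$. It is \emph{monotone} if $S\subseteq T$ implies $f(S)\le f(T)$. In this paper $f$ is always nonnegative and submodular.

\begin{definition}[Comparison oracle]
Given $S,T\subseteq V$, the comparison oracle returns the sign of $f(S)-f(T)$. A comparison-based algorithm has no other access to $f$.
\end{definition}

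We consider two problems. In the \emph{matroid problem}, $f$ is monotone, and we maximize it over the independent sets $\calI$ of a matroid given by an independence oracle. In the \emph{unconstrained problem}, we maximize $f$ over all subsets. In either case $O$ denotes an optimal set. If $f(O)=0$, every feasible set is optimal. Otherwise we may assume in the analysis that
\[
f(O)=1,
\]
because scaling $f$ changes no comparison. In the unconstrained problem, $f$ then takes values in $[0,1]$. In the matroid problem we use the truncation $g=\min\{f,1\}$, which is again monotone and submodular. A set that maximizes $f$ within a list also maximizes $g$ within that list.

The multilinear extension of a submodular $f:2^V\to[0,1]$ is $F(x)=\E_{R\sim x}f(R)$. We use three standard facts on $[0,1]^V$; see \cite{CCPV}.
\begin{itemize}
\item[(F1)] $\partial_eF(x)=\E_{R\sim x}[f(R+e)-f(R-e)]$.
\item[(F2)] If $x\le y$, then $\nabla F(x)\ge\nabla F(y)$. In particular, $F$ is concave on every line with a nonnegative direction.
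\item[(F3)] $|F(x+z)-F(x)-\langle\nabla F(x),z\rangle|\le n^2\|z\|_\infty^2$, since each second derivative has absolute value at most $2$.
\end{itemize}

\begin{definition}[Scales and rulers]
A map $\sigma:2^V\to\R$ is a \emph{$\nu$-scale} for a set function $\phi$ if
\[
\bigl|(\sigma(S)-\sigma(T))-(\phi(S)-\phi(T))\bigr|\le\nu\qquad\text{for all }S,T.
\]
Fix a positive integer $K$ and let $\eta=1/K$. A \emph{ruler} is a tuple $W=(W_1,\dots,W_p)$ of sets with $0\le p\le K$. Its \emph{reading} at $S$ is
\[
\sigma_W(S)=\eta\cdot\bigl|\{i:f(S)\ge f(W_i)\}\bigr|.
\]
\end{definition}

A reading costs at most $K$ comparisons. An algorithm need not recognize an accurate ruler. It can try every ruler in a list and keep the best of the resulting solutions.

\subsection{Rulers for monotone functions}

\begin{lemma}\label{lem:monoruler}
Let $f$ be monotone with $f(V)\ge1$. In time $n^{O(K^2)}$, one can construct from comparisons a list of rulers, one of which gives a $2\eta$-scale for $g=\min\{f,1\}$.
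\end{lemma}

\begin{proof}
For each $B\subseteq V$ with $|B|\le K$, sort the elements $e\notin B$ by increasing $f(B+e)$. Let $\calW$ consist of all unions of such a set $B$ with a prefix of its sorted list. Then $|\calW|=n^{O(K)}$ and $V\in\calW$. The list of rulers is $\calW^K$.

We claim that for every $S$ there is a set $Z\in\calW$ with
\begin{equation}\label{eq:dense}
f(Z)\le f(S)\qquad\text{and}\qquad g(Z)\ge g(S)-\eta.
\end{equation}
Start from $B=\emptyset$. While $f(B)<1$ and some $e\in S$ satisfies $f(B+e)-f(B)>\eta$, add this $e$ to $B$. The process ends with $B\subseteq S$ and $|B|\le K$. If $f(B)\ge1$, take $Z=B$.

Otherwise $S\setminus B$ lies in the prefix $P=\{e\notin B:f(B+e)-f(B)\le\eta\}$. Hence $f(B)\le f(S)\le f(B\cup P)$. Add the elements of $P$ to $B$ in sorted order. By submodularity, each step raises $f$ by at most $\eta$. The last set in this chain with value at most $f(S)$ satisfies \eqref{eq:dense}.

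For $i=1,\dots,K$, let $W_i$ be a set of least value among the members of $\calW$ with value at least $i\eta$. If $f(S)\ge f(W_i)$, then $i\eta\le g(S)$. Thus $\sigma_W(S)\le g(S)$. Conversely, take $Z$ from \eqref{eq:dense}. Every $i$ with $i\eta\le g(Z)$ satisfies $f(W_i)\le f(Z)\le f(S)$. Thus $\sigma_W(S)\ge g(Z)-\eta\ge g(S)-2\eta$. The function $\sigma_W-g$ therefore takes values in $[-2\eta,0]$.
\end{proof}

\subsection{Rulers for general functions}

Without monotonicity, we first restrict to a subcube on which every marginal value is small. For disjoint sets $X,Y$, let $Q(X,Y)=\{S:X\subseteq S\subseteq V\setminus Y\}$. The elements outside $X\cup Y$ are \emph{free}.

\begin{lemma}\label{lem:subcube}
Let $f$ take values in $[0,1]$. In time $n^{O(K)}$, one can construct from comparisons a list of subcubes, one of which contains $O$ and satisfies
\begin{equation}\label{eq:small}
|f(S+e)-f(S-e)|\le\eta\qquad\text{for all its sets $S$ and free elements $e$}.
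\end{equation}
\end{lemma}

\begin{proof}
Start from $A=\emptyset$, and repeatedly add to $A$ an element of $O$ that raises $f(A)$ by more than $\eta$. Start from $B=\emptyset$, and repeatedly add to $B$ an element outside $O$ that raises $f(V\setminus B)$ by more than $\eta$. Each process stops within $K$ steps. Set
\begin{align*}
X&=A\cup\{e\notin B:f((V\setminus B)-e)-f(V\setminus B)>\eta\},\\
Y&=B\cup\{e\notin A:f(A+e)-f(A)>\eta\}.
\end{align*}
The stopping rules give $X\subseteq O$ and $Y\cap O=\emptyset$. For $S\in Q(X,Y)$ and a free $e$, submodularity gives
\[
-\eta\le f(V\setminus B)-f((V\setminus B)-e)\le f(S+e)-f(S-e)\le f(A+e)-f(A)\le\eta.
\]
Given $A$ and $B$, each set in braces is a prefix of a list that can be sorted by comparisons. So it suffices to enumerate $A$, $B$ and the two prefix lengths, discarding choices with $X\cap Y\ne\emptyset$.
\end{proof}

On such a subcube, a path between two known sets provides a ruler for the values between them.

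\begin{lemma}\label{lem:pathruler}
Let $f$ take values in $[0,1]$, and let $S^-,S^+$ lie in a subcube satisfying \eqref{eq:small}, with $f(S^-)\le f(S^+)$. Join $S^-$ to $S^+$ by a shortest path of single-element changes. Some ruler $W$ made of sets on this path satisfies
\[
-2\eta\le\sigma_W(S)-\bigl(f(S)-f(S^-)\bigr)\le\eta
\]
for every $S$ with $f(S^-)-\eta\le f(S)\le f(S^+)+\eta$.
\end{lemma}

\begin{proof}
Let $\Delta=f(S^+)-f(S^-)$ and $p=\lfloor\Delta/\eta\rfloor\le K$. For $1\le i\le p$, let $W_i$ be the first set on the path with value at least $f(S^-)+i\eta$. By \eqref{eq:small}, its value is at most $f(S^-)+(i+1)\eta$.

Write $t=f(S)-f(S^-)\in[-\eta,\Delta+\eta]$. Every index counted in $\sigma_W(S)$ has $i\eta\le t$, so $\sigma_W(S)\le t^+\le t+\eta$. Every index $i\le p$ with $(i+1)\eta\le t$ is counted, so $\sigma_W(S)\ge\min\{\Delta-\eta,\,t-2\eta\}=t-2\eta$.
\end{proof}

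\section{Normal estimation from comparisons}\label{sec:normal}

In this section, algorithms receive a scale $\sigma$ in addition to the comparison oracle. Sections~\ref{sec:tables}--\ref{sec:gradient} concern a general submodular $f:2^V\to[0,1]$. Section~\ref{sec:onesided} concerns monotone functions with constraints.

\subsection{Testing a candidate normal on its level sets}\label{sec:tables}

Fix a base set $C$ and a disjoint block $U=\{e_1,\dots,e_q\}$. For $A\subseteq U$, let $h(A)=f(C\cup A)-f(C)$. Define
\begin{equation}\label{eq:ul}
u_e=h(\{e\}),\qquad l_e=h(U)-h(U-e),\qquad I(C,U)=\sum_{e\in U}(u_e-l_e).
\end{equation}
By submodularity,
\begin{equation}\label{eq:sandwich}
l_e\le h(A+e)-h(A)\le u_e\qquad\text{for }A\subseteq U,\ e\in U\setminus A.
\end{equation}
Consequently $l(A)\le h(A)\le u(A)$. The quantity $I(C,U)$ vanishes exactly when $h$ is modular. It plays the role of curvature.

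Given a candidate normal $c\in\R^U$, we build two tables. Set $\Hi_0[0]=\emptyset$. For $i=1,\dots,q$ and each $b\in\{c(A):A\subseteq\{e_1,\dots,e_i\}\}$, consider those of the two sets
\[
\Hi_{i-1}[b]\qquad\text{and}\qquad\Hi_{i-1}[b-c_{e_i}]+e_i
\]
that are defined. Let $\Hi_i[b]$ be one with the larger value of $h$. This takes at most one comparison. Define $\Lo_i[b]$ in the same way, keeping the smaller value. Let $\calT(c)$ be the collection of all entries of $\Hi_q$ and $\Lo_q$.

\begin{lemma}\label{lem:table}
For every $A\subseteq U$, there are $A^+,A^-\in\calT(c)$ with
\[
c(A^+)=c(A^-)=c(A),\qquad h(A^+)\ge l(A),\qquad h(A^-)\le u(A).
\]
\end{lemma}

\begin{proof}
By construction, $\Hi_i[b]\subseteq\{e_1,\dots,e_i\}$ and $c(\Hi_i[b])=b$. Let $A_i=A\cap\{e_1,\dots,e_i\}$ and $H_i=\Hi_i[c(A_i)]$. If $e_i\notin A$, then $H_{i-1}$ is a candidate for $H_i$, so $h(H_i)\ge h(H_{i-1})$. If $e_i\in A$, then $H_{i-1}+e_i$ is a candidate, so $h(H_i)\ge h(H_{i-1})+l_{e_i}$ by \eqref{eq:sandwich}. Summing over $i$ gives $h(H_q)\ge l(A)$, and we take $A^+=H_q$. The argument for $A^-=\Lo_q[c(A)]$ uses the other inequality in \eqref{eq:sandwich}.
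\end{proof}

\subsection{Normal estimation on a block}

The estimator repeatedly corrects $c$ on the table entry where $c$ disagrees most with the scale.

\begin{algorithm}[ht]
\caption{Normal estimation on a block}\label{alg:block}
\begin{algorithmic}[1]
\State \textbf{Input:} disjoint sets $C,U$, a scale $\sigma$, accuracy $\nu\in(0,1]$.
\State Set $\alpha=\nu/n$, $T=\lceil n^2/\nu^2\rceil$ and $c^1=0$. Write $\tilde h(A)=\sigma(C\cup A)-\sigma(C)$.
\For{$t=1,\dots,T$}
\State Find $A_t\in\calT(c^t)$ maximizing $|\tilde h(A)-c^t(A)|$, and call the maximum $r_t$.
\State Set $\theta_t=1$ if $\tilde h(A_t)\ge c^t(A_t)$, and $\theta_t=-1$ otherwise.
\State Set $c^{t+1}=c^t+\alpha\theta_t\one_{A_t}$.
\EndFor
\State \Return the vector $c^t$ with the smallest $r_t$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Normal estimation]\label{thm:block}
Algorithm~\ref{alg:block} uses $\poly(n,1/\nu)$ operations, comparisons and readings. If $\sigma$ is a $\nu$-scale for $f$, then its output $c$ satisfies
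\[
\|c-m\|_1\le3I(C,U)+6\nu\qquad\text{for every $m\in\R^U$ with $l\le m\le u$}.
\]
\end{theorem}

\begin{proof}
Each coordinate of $c^t$ is an integer multiple of $\alpha$ of absolute value at most $T\alpha$. Each table therefore has at most $2nT+1$ entries per stage, which proves the complexity bound.

Write $I=I(C,U)$. Every $A\subseteq U$ satisfies $|\tilde h(A)-u(A)|\le I+\nu$. Hence $\theta_t\bigl(u(A_t)-c^t(A_t)\bigr)\ge r_t-I-\nu$, and
\[
\|c^{t+1}-u\|_2^2\le\|c^t-u\|_2^2-2\alpha(r_t-I-\nu)+\alpha^2n.
\]
Since $\|c^1-u\|_2^2\le n$, summing over $t$ gives
\[
\min_t r_t\le I+\nu+\frac{n}{2\alpha T}+\frac{\alpha n}{2}\le I+2\nu.
\]
Thus the output satisfies $|h(A)-c(A)|\le I+3\nu$ for all $A\in\calT(c)$.

Apply Lemma~\ref{lem:table} to $A=\{e:l_e>c_e\}$. It gives
\[
\sum_{e\in U}(l_e-c_e)^+=l(A)-c(A)\le h(A^+)-c(A^+)\le I+3\nu.
\]
Applying it to $A=\{e:c_e>u_e\}$ and using $A^-$ gives $\sum_e(c_e-u_e)^+\le I+3\nu$. Finally, sum the inequalities $|c_e-m_e|\le(l_e-c_e)^++(c_e-u_e)^++(u_e-l_e)$ over $e$.
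\end{proof}

\subsection{From block normals to gradients}\label{sec:gradient}

To make the curvature term small, we split $V$ into a constant number of random blocks. This takes the place of shrinking the comparison radius. The total curvature of the blocks can still be large at a particular point, so we also average over a short shift along the diagonal.

Let $1/\tau\ge6$ be an integer and let $k=\tau^{-3}$. Let $s$ be uniformly distributed on the multiples of $1/k$ in $[-\tau,\tau]$. Define
\[
F_\tau(x)=\E_sF(x+s\one)\qquad\text{for }x\in[3\tau,1-3\tau]^V.
\]
This function takes values in $[0,1]$ and inherits (F2) and (F3).

\begin{theorem}[Gradient estimation]\label{thm:gradient}
There is a randomized procedure that, given $x\in[3\tau,1-3\tau]^V$ and a scale $\sigma$, computes a vector $\hat a$ using $\poly(n,1/\tau)$ operations, comparisons and readings. If $\sigma$ is a $\tau^4$-scale for $f$, then
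\[
\E\|\hat a-\nabla F_\tau(x)\|_1\le13\tau.
\]
\end{theorem}

\begin{proof}
One sample is generated as follows. Draw $s$, put $z=x+s\one$, and draw $R\sim z$. Independently assign each element to one of $k$ blocks, uniformly at random. For every block $U$, run Algorithm~\ref{alg:block} with $C=R\setminus U$ and $\nu=\tau^4$. Concatenate the outputs into $c\in\R^V$.

Let $m_e=f(R+e)-f(R-e)$. By (F1), $\E m=\nabla F_\tau(x)$. By \eqref{eq:sandwich}, $l_e\le m_e\le u_e$, where $l_e$ and $u_e$ refer to the block of $e$. Summing Theorem~\ref{thm:block} over the blocks gives
\begin{equation}\label{eq:sumblocks}
\|c-m\|_1\le3\sum_{e\in V}(u_e-l_e)+6k\tau^4.
\end{equation}

Condition on $s$, and let $U$ be the block of $e$. Every other element $j$ lies in $R\setminus U$ independently with probability $(1-1/k)z_j\ge z_j-1/k$. Likewise, it lies in $R\cup U$ independently with probability $z_j+(1-z_j)/k\le z_j+1/k$. By (F1) and (F2),
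\[
\E[u_e-l_e\mid s]\le\partial_eF(z-\one/k)-\partial_eF(z+\one/k).
\]
Let $\psi(t)=F(x+t\one)$. This function is concave on $[-3\tau,3\tau]$ and takes values in $[0,1]$. Hence $|\psi'|\le1/\tau$ on $[-2\tau,2\tau]$. Sum the last display over $e$ and average over the $2\tau k+1$ values of $s$. The resulting sum telescopes to four terms, so
\[
\E\sum_{e\in V}(u_e-l_e)\le\E_s\bigl[\psi'(s-1/k)-\psi'(s+1/k)\bigr]\le\frac{4/\tau}{2\tau k}=2\tau.
\]
With \eqref{eq:sumblocks}, this gives $\E\|c-m\|_1\le12\tau$.

Let $\hat a$ be the average of $N=n^2/\tau^2$ independent samples of $c$. Since $|m_e|\le1$, the average of the corresponding vectors $m$ has expected $\ell_1$ distance at most $n/\sqrt N=\tau$ from $\nabla F_\tau(x)$. The triangle inequality completes the proof.
\end{proof}

\subsection{One-sided estimation for monotone functions}\label{sec:onesided}

A constraint may force almost every coordinate of $x$ to be close to zero, where Theorem~\ref{thm:gradient} does not apply. For monotone functions, we instead test only whether a candidate normal is too small on the unknown optimal set. In this subsection $f$ is monotone, $O\in\calI$, $f(O)=1$ and $g=\min\{f,1\}$. Fix a positive integer $1/\tau$, and set
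\[
\nu=\tau^2/18,\qquad\alpha=\nu/n,\qquad T=n^2/\nu^2.
\]

Given a set $R$, let $h(A)=g(R\cup A)-g(R)$. Let $c$ be a vector whose coordinates are positive multiples of $\alpha$. The \emph{budget table} of $(R,c)$ consists of sets $A_b$ for $b=0,\alpha,2\alpha,\dots,1$. In increasing order of $b$, choose $A_b$ to maximize $f(R\cup A)$ among
\[
A=\emptyset\qquad\text{and}\qquad A=A_{b-c_e}+e\quad(e\in V,\ c_e\le b).
\]
The table costs $O(n/\alpha)$ comparisons, and $c(A_b)\le b$ by induction.

\begin{lemma}\label{lem:budget}
If $c(O)\le h(O)-\tau$, then the budget table contains a set $A$ with $h(A)-c(A)\ge3\nu$.
\end{lemma}

\begin{proof}
Let $b$ be the largest index with $h(A_b)\ge(1+\tau/2)b$. It exists because $b=0$ qualifies.

Suppose that $h(A_b)<\tau/2$. Submodularity, monotonicity and $c(O)\le1$ give
\[
\sum_{e\in O}\bigl(h(A_b+e)-h(A_b)\bigr)\ge h(O)-h(A_b)>c(O)+\tau/2\ge(1+\tau/2)c(O).
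\]
Hence some $e\in O$ satisfies $h(A_b+e)\ge(1+\tau/2)(b+c_e)$. As $h\le1$, we have $b+c_e\le1$. The set $A_b+e$ is therefore a candidate for $A_{b+c_e}$, so the index $b+c_e$ also qualifies. This contradicts the choice of $b$.

Thus $h(A_b)\ge\tau/2$, and
\[
h(A_b)-c(A_b)\ge h(A_b)-b\ge\frac{\tau}{2+\tau}\,h(A_b)\ge\frac{\tau^2}{6}=3\nu.\qedhere
\]
\end{proof}

Algorithm~\ref{alg:direction} keeps one candidate normal for each of several base sets. It raises a candidate when the table shows that the candidate is too small. Otherwise it selects a feasible set and lowers all candidates on that set. The selected sets turn out to be good on average.

\begin{algorithm}[ht]
\caption{Ascent direction from one-sided tests}\label{alg:direction}
\begin{algorithmic}[1]
\State \textbf{Input:} sets $R_1,\dots,R_N$, a scale $\sigma$, and linear optimization over $\calI$.
\State Set $c^j=\alpha\one$ for $j=1,\dots,N$. Write $\tilde h_j(A)=\sigma(R_j\cup A)-\sigma(R_j)$.
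\For{$t=1,\dots,T$}
\While{the budget table of some $(R_j,c^j)$ contains $A$ with $\tilde h_j(A)-c^j(A)\ge2\nu$}
\State \emph{Raise:} $c^j\gets c^j+\alpha\one_A$.
\EndWhile
\State Choose $B_t\in\calI$ maximizing $\sum_jc^j(B)$ over $B\in\calI$.
\State \emph{Lower:} $c^j\gets\max\{c^j-\alpha\one_{B_t},\,\alpha\one\}$ for every $j$.
\EndFor
\State \Return $v=\frac1T\sum_t\one_{B_t}$.
\end{algorithmic}
\end{algorithm}

We abort the algorithm if it makes more than $N(n+T)/(\alpha\nu)$ raises. It then uses $\poly(n,N,1/\tau)$ operations and oracle calls, even when the scale is inaccurate.

\begin{theorem}[Ascent direction]\label{thm:direction}
Let $\sigma$ be a $\nu$-scale for $g$, and let $m^j_e=g(R_j+e)-g(R_j)$. Then Algorithm~\ref{alg:direction} does not abort, and its output satisfies
\[
\frac1N\sum_{j=1}^N\langle m^j,v\rangle\ge1-\frac1N\sum_{j=1}^Ng(R_j)-2\tau.
\]
\end{theorem}

\begin{proof}
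Let $h_j(A)=g(R_j\cup A)-g(R_j)$ and $w^j=m^j+\alpha\one$. Submodularity gives $w^j(A)\ge h_j(A)$ for all $A$. Monotonicity gives $h_j(O)=1-g(R_j)$. We track the potential
\[
\Psi=\frac1N\sum_j\|c^j-w^j\|_2^2,
\]
which is initially at most $n$.

At a raise, $w^j(A)-c^j(A)\ge h_j(A)-c^j(A)\ge\nu$. The potential therefore falls by at least $(2\alpha\nu-\alpha^2n)/N=\alpha\nu/N$.

At a lowering step, the maximum with $\alpha\one$ cannot increase the distance to $w^j$, because $w^j\ge\alpha\one$. The change in the potential is therefore at most
\begin{equation}\label{eq:lower}
\frac{2\alpha}{N}\sum_j\bigl(w^j(B_t)-c^j(B_t)\bigr)+\alpha^2n,
\end{equation}
where $c^j$ denotes the candidate just before the step. Since $w^j\le2\cdot\one$, this is at most $5\alpha n=5\nu\le1$. As $\Psi\ge0$, there are at most $N(n+T)/(\alpha\nu)$ raises, and the algorithm does not abort.

When $B_t$ is chosen, no raise is available. Every set $A$ in the $j$th table thus has $h_j(A)-c^j(A)<3\nu$. By Lemma~\ref{lem:budget}, $c^j(O)>h_j(O)-\tau$ for every $j$. Put $\Gamma=1-\frac1N\sum_jg(R_j)$. The choice of $B_t$ gives
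\[
\frac1N\sum_jc^j(B_t)\ge\frac1N\sum_jc^j(O)\ge\Gamma-\tau.
\]
Substitute this into \eqref{eq:lower} and sum over $t$. Since the final potential is nonnegative,
\[
\frac1N\sum_j\langle w^j,v\rangle\ge\Gamma-\tau-\frac{n}{2\alpha T}-\frac{\alpha n}{2}=\Gamma-\tau-\nu.
\]
Replacing $w^j$ by $m^j$ loses at most $\alpha n=\nu$. The claim follows because $2\nu\le\tau$.
\end{proof}

\section{Two comparison-based maximization methods}\label{sec:methods}

We now combine the rulers with the estimators. Throughout this section,
\[
\epsilon,\delta\in(0,1),\qquad\tau=1/\lceil20/\epsilon\rceil.
\]
We will use the following elementary bound. If $Z\in[0,1]$ and $\E Z\ge\rho$, then
\begin{equation}\label{eq:markov}
\Pr[Z\ge\rho-\tau]\ge\tau.
\end{equation}
This is trivial if $\rho\le\tau$, and otherwise follows from $\E Z\le\rho-\tau+\Pr[Z\ge\rho-\tau]$.

\subsection{Continuous greedy from comparisons}

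Let $G$ be the multilinear extension of $g=\min\{f,1\}$. Set $L=n^2/\tau$, $N=n^2/\tau^2$ and $x^0=0$. For $i=0,\dots,L-1$, draw independent sets $R_1,\dots,R_N\sim x^i$, obtain $v^i$ from Algorithm~\ref{alg:direction}, and set
\begin{equation}\label{eq:cg}
x^{i+1}=x^i+v^i/L.
\end{equation}

\begin{lemma}\label{lem:cg}
Given a $(\tau^2/18)$-scale for $g$, the iteration \eqref{eq:cg} produces an explicit convex combination $x^L$ of indicator vectors of members of $\calI$, with $\E G(x^L)\ge1-1/e-4\tau$.
\end{lemma}

\begin{proof}
The point $x^L$ is the average of the indicator vectors of all selected sets $B_t$, which proves the first assertion.

Condition on $x^i=x$, and let $\mu_e=\E_{R\sim x}[g(R+e)-g(R)]$. By (F1) and monotonicity, $\nabla G(x)\ge\mu$. The sample mean $\bar m=\frac1N\sum_jm^j$ satisfies $\E\|\bar m-\mu\|_1\le n/\sqrt N=\tau$. Since $v^i\in[0,1]^V$, Theorem~\ref{thm:direction} gives
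\[
\E\langle\nabla G(x),v^i\rangle\ge\E\langle\bar m,v^i\rangle-\E\|\bar m-\mu\|_1\ge1-G(x)-3\tau.
\]
The remainder in (F3) is at most $n^2/L^2=\tau/L$. Therefore
\[
1-4\tau-\E G(x^{i+1})\le\Bigl(1-\frac1L\Bigr)\bigl(1-4\tau-\E G(x^i)\bigr).
\]
As $G(0)\ge0$, iterating gives $\E G(x^L)\ge(1-1/e)(1-4\tau)\ge1-1/e-4\tau$.
\end{proof}

We round $x^L$ by \emph{swap rounding} \cite{CVZ}. Given a point $x$ as a convex combination of bases of a matroid, this polynomial-time procedure returns a random base $S$. For every submodular function, the expected value of $S$ is at least the multilinear extension at $x$. The procedure queries only the matroid.

\begin{theorem}[Matroid constraint]\label{thm:matroid}
There is a randomized comparison-based algorithm with running time $n^{O(\epsilon^{-4})}\log(2/\delta)$ and the following guarantee. For every matroid and every nonnegative monotone submodular $f$, it returns an independent set $\hat S$ such that, with probability at least $1-\delta$,
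\[
f(\hat S)\ge(1-1/e-\epsilon)\max_{S\in\calI}f(S).
\]
\end{theorem}

\begin{proof}
Construct the list in Lemma~\ref{lem:monoruler} with $K=36/\tau^2$. For each ruler, make $\lceil\tau^{-1}\ln(1/\delta)\rceil$ independent runs of \eqref{eq:cg}, and apply swap rounding to every run that does not abort. The linear optimization in Algorithm~\ref{alg:direction} is done by the matroid greedy algorithm. All weights are positive, so each $B_t$ is a base, as swap rounding requires. Return the best rounded set, found by comparisons, or $\emptyset$ if there is none. The list has $n^{O(\epsilon^{-4})}$ rulers, and each run takes time $\poly(n,1/\epsilon)$.

One ruler gives a $(\tau^2/18)$-scale for $g$. With this ruler, each run returns a base $S$ with $\E g(S)\ge1-1/e-4\tau$, by Lemma~\ref{lem:cg}. By \eqref{eq:markov}, each run has $f(S)\ge g(S)\ge1-1/e-5\tau$ with probability at least $\tau$. All these runs fail with probability at most $\delta$, and $5\tau\le\epsilon$.
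\end{proof}

\begin{remark}
Lemma~\ref{lem:cg} uses the constraint only through linear optimization over $\calI$. It therefore holds for every set family with such an oracle, and it can be combined with any rounding procedure that does not query the objective.
\end{remark}

\subsection{Double greedy from comparisons}

Now let $f$ take values in $[0,1]$, with $f(O)=1$. Algorithm~\ref{alg:dg} moves two points towards each other, using the gradient estimates of Theorem~\ref{thm:gradient}.

\begin{algorithm}[ht]
\caption{Double greedy with estimated gradients}\label{alg:dg}
\begin{algorithmic}[1]
\State \textbf{Input:} a scale $\sigma$.
\State Set $L=4n^2/\tau$, $\lambda=(1-6\tau)/L$, $x=3\tau\one$ and $y=(1-3\tau)\one$.
\For{$i=1,\dots,L$}
\State With fresh randomness, compute estimates $\hat a$ of $\nabla F_\tau(x)$ and $\hat b$ of $-\nabla F_\tau(y)$.
\State For each $e$, set $r_e=\hat a_e^+/(\hat a_e^++\hat b_e^+)$, or $r_e=1/2$ if the denominator is zero.
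\State Set $x\gets x+\lambda r$ and $y\gets y-\lambda(\one-r)$.
\EndFor
\State Draw $s$ as in Section~\ref{sec:gradient} and \Return $S\sim x+s\one$.
\end{algorithmic}
\end{algorithm}

The next lemma shows that the basic inequality behind double greedy is stable under estimation errors.

\begin{lemma}\label{lem:scalar}
Let $a,b,\hat a,\hat b\in\R$ with $a+b\ge0$, and compute $r$ from $\hat a,\hat b$ as in Algorithm~\ref{alg:dg}. Then
\[
q(a,b):=ra+(1-r)b-2\max\{rb,(1-r)a\}\ \ge\ -2\bigl(|a-\hat a|+|b-\hat b|\bigr).
\]
\end{lemma}

\begin{proof}
Let $d=|a-\hat a|+|b-\hat b|$. If $\hat a,\hat b\le0$, then $r=1/2$ and $a,b\le d$. In this case $q(a,b)=(a+b)/2-\max\{a,b\}\ge-d$.

In every other case, $q(\hat a,\hat b)\ge0$. Indeed, it equals $(\hat a-\hat b)^2/(\hat a+\hat b)$ if both estimates are positive, and it equals the positive estimate if only one is. For fixed $r$, the function $q$ is the minimum of two linear forms with coefficients in $[-2,1]$. Hence $q(a,b)\ge q(\hat a,\hat b)-2d\ge-2d$.
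\end{proof}

\begin{lemma}\label{lem:dg}
Given a $\tau^4$-scale for $f$, Algorithm~\ref{alg:dg} returns a set $S$ with $\E f(S)\ge1/2-18\tau$.
\end{lemma}

\begin{proof}
After $i$ iterations, $y-x=(1-6\tau-i\lambda)\one$. Thus both points stay in $[3\tau,1-3\tau]^V$, and they coincide at the end. Define $o$ by $o_e=y_e$ for $e\in O$ and $o_e=x_e$ otherwise. Let
\[
\Phi=F_\tau(x)+F_\tau(y)+2F_\tau(o).
\]

Consider one iteration, and write $a=\nabla F_\tau(x)$ and $b=-\nabla F_\tau(y)$. Since $x\le o\le y$, (F2) gives $-b\le\nabla F_\tau(o)\le a$. The coordinate $o_e$ falls by $\lambda(1-r_e)$ if $e\in O$, and it rises by $\lambda r_e$ otherwise. The first-order change of $\Phi$ is therefore at least
\[
\lambda\sum_e\Bigl(r_ea_e+(1-r_e)b_e-2\max\{r_eb_e,(1-r_e)a_e\}\Bigr).
\]
By Lemma~\ref{lem:scalar} and (F3), the actual change is at least
\[
-2\lambda\bigl(\|a-\hat a\|_1+\|b-\hat b\|_1\bigr)-4n^2\lambda^2.
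\]
We have $4n^2\lambda\le\tau$. By Theorem~\ref{thm:gradient}, the conditional expectation of the change is thus at least $-53\tau\lambda$. Since $L\lambda\le1$, the expected total change is at least $-53\tau$.

It remains to bound the initial value of $\Phi$. Let $p=4\tau$. Initially, each point $z=o+s\one$ satisfies $\|z-\one_O\|_\infty\le p$. Put $z'=\max\{z,\one_O\}$. The segment from $\one_O$ to $z'$ has a nonnegative direction, and it stays in the cube when extended by the factor $1/p$. Concavity and nonnegativity give $F(z')\ge(1-p)f(O)$. The segment from $z'$ to $z$ has a nonpositive direction and can be extended in the same way, so $F(z)\ge(1-p)F(z')$. Hence initially $F_\tau(o)\ge1-8\tau$ and $\Phi\ge2-16\tau$.

At the end, $x=y=o$. Therefore $4\,\E f(S)=\E\Phi\ge2-69\tau$.
\end{proof}

The ruler of Lemma~\ref{lem:pathruler} is accurate only near the range of values seen so far. We handle this by restarting. A set far outside that range widens it, which can happen only a constant number of times.

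\begin{theorem}[Unconstrained maximization]\label{thm:usm}
There is a randomized comparison-based algorithm with running time $n^{O(\epsilon^{-4})}\log(2/\delta)$ and the following guarantee. For every nonnegative submodular $f$, it returns a set $\hat S$ such that, with probability at least $1-\delta$,
\[
f(\hat S)\ge(1/2-\epsilon)\max_{S\subseteq V}f(S).
\]
\end{theorem}

\begin{proof}
Let $K=3/\tau^4$, $\eta=1/K$ and $J=\lceil\tau^{-1}\ln((K+1)/\delta)\rceil$. Process each subcube $Q(X,Y)$ in the list of Lemma~\ref{lem:subcube} separately. Regard $f$ on this subcube as a submodular function of the free elements, keeping $n$ as an upper bound on their number. Set $S^-=S^+=X$, and perform $K+1$ rounds of the following two steps.
\begin{enumerate}
\item Fix a shortest path from $S^-$ to $S^+$. For every ruler made of sets on this path, run Algorithm~\ref{alg:dg} independently $J$ times.
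\item Replace $S^-$ and $S^+$ by the worst and the best among themselves and all sets read during these runs.
\end{enumerate}
Return the best output of all runs on all subcubes. There are $n^{O(K)}$ subcubes and $n^{O(K)}$ rulers per round. Each run takes time $\poly(n,1/\epsilon)$, whatever the ruler. This proves the time bound.

Consider a subcube that contains $O$ and satisfies \eqref{eq:small}, and condition on the history before one of its rounds. Call a set \emph{in range} if its value lies in $[f(S^-)-\eta,\,f(S^+)+\eta]$. Let $W$ be the ruler from Lemma~\ref{lem:pathruler}. For the analysis only, define on this subcube
\[
\sigma^*(S)=\begin{cases}\sigma_W(S)&\text{if $S$ is in range},\\ f(S)-f(S^-)&\text{otherwise}.\end{cases}
\]
This is a $3\eta$-scale, and $3\eta=\tau^4$. By Lemma~\ref{lem:dg} and \eqref{eq:markov}, a run with $\sigma^*$ returns a set of value at least $1/2-19\tau$ with probability at least $\tau$. Call such a set \emph{good}.

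With the same random choices, the runs with $\sigma_W$ and $\sigma^*$ agree until they read a set that is out of range. So, with probability at least $\tau$, a run with $\sigma_W$ either returns a good set or reads a set out of range. By a union bound, with probability at least $1-(K+1)(1-\tau)^J\ge1-\delta$, one of these two events occurs in every round.

A round that reads a set out of range increases $f(S^+)-f(S^-)$ by more than $\eta$. This difference never decreases and never exceeds $1$, so there are at most $K$ such rounds. Some round therefore returns a good set. Since $19\tau\le\epsilon$, the theorem follows.
\end{proof}

\begin{remark}[Function-free form of the guarantees]
The output distribution of either algorithm depends on $f$ only through its ordering of the subsets. For each function inducing this ordering, the feasible sets that meet the stated guarantee form an upper set of the ordering. These upper sets are nested and finite in number, so one of them is the intersection of all. Hence, with probability at least $1-\delta$, the output meets the guarantee simultaneously for \emph{every} function that induces the ordering and satisfies the hypotheses of the theorem.
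\end{remark}

\subsection{Lower bounds for comparison-based methods}

For every fixed $\epsilon>0$, a randomized algorithm needs exponentially many value queries to attain the ratio $1-1/e+\epsilon$ for monotone submodular functions under a cardinality constraint \cite{NW,Von}. The same holds for the ratio $1/2+\epsilon$ for nonnegative submodular functions without constraints \cite{FMV}. Two value queries answer one comparison, so both bounds apply to comparison-based algorithms. Together with Theorems~\ref{thm:matroid} and~\ref{thm:usm}, they give the answer to Question~\ref{q:main}.

\begin{corollary}
The supremum of the ratios attainable by randomized polynomial-time comparison-based algorithms is $1-1/e$ for the matroid problem and $1/2$ for the unconstrained problem. Both values are the same as with a value oracle.
\end{corollary}

\section{Summary, remarks and future directions}\label{sec:summary}

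We determined the approximation thresholds of two basic submodular maximization problems in the comparison model. The proofs separate two tasks. A ruler, chosen from a list of polynomial size, fixes the overall scale of the function to constant accuracy. Comparisons within the level sets of a candidate normal then supply the fine information that the ruler lacks. Because the resulting error bounds do not grow with $n$, the classical first-order methods keep their ratios.

The exponent of our running time depends on $\epsilon$. We have not obtained a running time polynomial in both $n$ and $1/\epsilon$, nor the exact ratios $1-1/e$ and $1/2$, all of which are available with values. Our algorithms are also randomized, and we do not know whether this is necessary.

Two other problems lie outside our analysis. For nonmonotone maximization under constraints, the proof of Lemma~\ref{lem:budget} breaks down, since a set of small gain may destroy much of the value of the optimal set. Exact minimization of a general submodular function with polynomially many comparisons also remains open. It appears to require far more precision than a ruler of constant accuracy provides.

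\end{document}
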